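\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\pt}[1]{\par\bigskip\refstepcounter{subsection}\noindent{\bf(\thesubsection)}\ {\it #1}\ }
\newenvironment{stmt}[1]{\par\bigskip\refstepcounter{subsection}\noindent{\bf(\thesubsection)}\ {\sc #1.}---\ \itshape}{\par\medskip}
\newenvironment{thm}{\par\medskip\noindent{\sc Theorem.}---\ \itshape}{\par\medskip}
\newenvironment{proof}{\par\noindent{\it Proof.}\ }{\hfill$\square$\par\medskip}

\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Hk}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
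\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Nm}{Nm}

\title{Generalized theta functions as automorphic forms modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\M$ be the stack of quasi-parabolic $G$-bundles on a pointed curve $X$ of odd characteristic $p$, for any simple and simply connected $G$, and let $q$ be a power of $p$. We construct commuting Hecke operators, depending algebraically on a point of $X$, on the space of generalized theta functions $H^0(\M,\omega^{(1-q)/2})$. We prove that they are generically invertible on every curve. Each eigenvector defines a Hecke eigensheaf on $\M$ with coefficients in $\F_q$ and of generic rank one. Over a finite field, the values of these theta functions at rational points are automorphic forms modulo $p$ of Steinberg type, on which our operators induce the usual Hecke operators.
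\end{abstract}

\section{Introduction.}

\pt{}\label{th:A}
Let $p$ be an odd prime, $q$ a power of $p$, and $k=\overline{\F}_p$. Let $G$ be a split, simple and simply connected group with Borel subgroup $B$ and dual Coxeter number $h$, and let $\rho$ be half the sum of the positive roots. Consider a smooth projective connected curve $X$ of genus $g$ over $k$ and a set $S=\{p_1,\dots,p_n\}$ of $n\geq1$ points. We write $\M$ for the stack of $G$-bundles on $X$ with a reduction to $B$ at each $p_i$.

Over $\mathbb C$, Laszlo and Sorger \cite{LS} computed the Picard group of this stack, identified the sections of its line bundles (the \emph{generalized theta functions}) with conformal blocks, and extracted a square root of its canonical bundle. We show that in characteristic $p$ this square root $\K$ makes theta functions into automorphic forms. Put
$$V_q=H^0(\M,\K^{1-q}).$$
These are the theta functions of level $(q-1)h$ and of weight $(q-1)\rho$ at each $p_i$. For a dominant coweight $\lambda$ put $d_\lambda=\langle2\rho,\lambda\rangle$, an even integer.

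\begin{thm}
For every dominant coweight $\lambda$ there are a line bundle $A_\lambda$ on $X$, with $A_\lambda^2\simeq\Omega_X(S)^{d_\lambda}$, and a canonical element
$$H_\lambda\in\End(V_q)\otimes H^0(X,A_\lambda^{q-1})$$
with the following properties.

$(a)$ The operators $H_\lambda(y)$, for all $\lambda$ and all $y\in X$, commute.

$(b)$ Over $X-S$ there is an isomorphism $A_\lambda\otimes A_\mu\simeq A_{\lambda+\mu}$ under which $H_\lambda H_\mu=H_{\lambda+\mu}$.

$(c)$ Each $H_\lambda(p_i)$ is a nonzero multiple of the identity.
\end{thm}

An \emph{eigenvector} is a nonzero $s\in V_q$ with $H_\lambda s=s\otimes a_\lambda$ for all $\lambda$. By $(c)$ no eigenvalue $a_\lambda$ is zero. It is a section of $A_\lambda^{q-1}\simeq\Omega_X(S)^{(q-1)\langle\rho,\lambda\rangle}$ with no zero on $S$.

\pt{}\label{th:B}
A section $s$ of the $(1-q)$-th power of a line bundle defines an \'etale sheaf $\cF_s$ of $\F_q$-vector spaces. It is a Kummer local system of rank one on the locus $s\neq0$, extended by zero (\ref{kummer}). Let
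$$\M\times X\xleftarrow{\ \pi\ }\Hk_\lambda\xrightarrow{\ \pi'\ }\M$$
be the closed Hecke correspondence of type $\lambda$ (\ref{hecke}). At each $p_i$ and for each node of the affine Dynkin diagram, $\M$ is a $\PP^1$-bundle over a stack of parahoric torsors. We call these the \emph{simple fibrations}.

\begin{thm}
$(a)$ The dimension of $V_q$ is finite and at least the Verlinde number of the same level and weights. If $g\geq1$ or $n$ is even, then $V_q\neq0$, so that eigenvectors exist.

$(b)$ If $s$ is an eigenvector, then $\cF_s$ is a nonzero Hecke eigensheaf with nonzero eigenvalues: for all $\lambda$,
$$R\pi_*\pi'^*\cF_s\,[d_\lambda]\simeq\cF_s\boxtimes\cF_{a_\lambda}.$$
It is of Steinberg type, that is, its derived direct image by every simple fibration vanishes.
\end{thm}

With coefficients in characteristic $p$ the intersection complex of a Schubert variety is the shifted constant sheaf, by Cass \cite{C1}. So the left side in $(b)$ is the Hecke functor of his Satake equivalence.

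\pt{}\label{th:C}
Suppose that $X$ and the $p_i$ are defined over $\F_q$. If $\ell$ is a line over $\F_q$, then $\ell^{\otimes(q-1)}$ is canonically trivial. Hence every $s\in V_q$ defines a function $f_s:\M(\F_q)\to k$. For a closed point $y$ of the $\F_q$-curve $X-S$, let $T_{y,\lambda}$ be the classical Hecke operator which sums over the modifications at $y$ of type $\leq\lambda$. These operators span the spherical Hecke algebra at $y$.

\begin{thm}
$(a)$ The function $f_s$ has finite support, and its sum over the rational points of any rational fibre of a simple fibration is zero. If $y_1,\dots,y_e\in X(k)$ are the points above $y$, then
$$T_{y,\lambda}f_s=f_{H_\lambda(y_1)\cdots H_\lambda(y_e)s}.$$

$(b)$ Let $s$ be an eigenvector. For every power $Q$ of $q$ such that $s$ is defined over $\F_Q$, the function $E\mapsto\Nm s(E)$ from $\M(\F_Q)$ to $\F_q$ is an eigenfunction of all the $T_{y,\lambda}$, with eigenvalues $\Nm a_\lambda(y)$. It is nonzero for all large such $Q$.

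$(c)$ If $n$ is even, there is $c>0$ such that for all large powers $Q$ of $q$ the functions $f_s$, $s\in V_Q$, form a Hecke module of dimension at least $c\,Q^{\dim\M}$.
\end{thm}

In $(a)$ we use the $\F_q$-structure of the line $\bigotimes_jA_\lambda(y_j)$. In $(b)$, $\Nm$ is the norm from the residue field to $\F_q$, computed in any rational basis of $\K_E$ or of $A_\lambda(y)$. Thus a single theta function gives eigenforms over all large finite fields of definition at once, and their eigenvalues are read off from pluricanonical forms on the curve.

\pt{}
The canonical square root is the starting point of two earlier constructions. Beilinson and Drinfeld \cite{BD} obtain Hecke eigensheaves over $\mathbb C$ from the differential operators on $\K$. Etingof, Frenkel and Kazhdan \cite{EFK}, after Braverman and Kazhdan, define Hecke operators on half-densities over a local field by integration. We borrow their use of the relative canonical bundle of the Hecke correspondence, and replace integration by the action of Frobenius on coherent cohomology. A similar replacement gives the solutions modulo $p$ of the Knizhnik--Zamolodchikov equations of Schechtman and Varchenko \cite{SV}.

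With $p$-torsion coefficients, the local theory is due to Cass \cite{C1,C2}. For $GL_2$, B\"ockle \cite{Bo} attached crystals of rank one on the curve to Drinfeld eigenforms. We know of no earlier construction of cuspidal eigensheaves with such coefficients on a stack of $G$-bundles. A different link between the Verlinde formula and characteristic $p$ is Wakabayashi's count of dormant opers \cite{W}, conjectured by Joshi.

\pt{}
All three theorems come from Proposition \ref{main}, which says that $\K$ is itself a Hecke eigensheaf among coherent sheaves, over the whole of $X$. The delicate point is that the resulting operators might be nilpotent. To exclude this we move the point $y$ to a marked point, as in Gaitsgory's construction of central sheaves \cite{G}. There the Schubert variety breaks into pieces, and we compute the operator by counting points.

The results stop short of a Langlands correspondence modulo $p$. We do not prove that the $H_\lambda$ are diagonalizable or that $s\mapsto f_s$ is injective, and we do not characterize its image. For $SL_2$ the degrees suggest that the eigenvalues are the Hasse invariants of Mochizuki's nilpotent indigenous bundles \cite{M}; this is not proved here either.

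\section{Frobenius and line bundles.}

In this section schemes and stacks are defined over $\F_q$ or over an extension of it.

\pt{The trace.}\label{trace}
Let $L$ be a line bundle on $Y$. A section $s$ of $L^{1-q}$ defines the $q$-linear endomorphism
$$\varphi_s:L\to L,\qquad v\mapsto s\cdot v^q,$$
and every $q$-linear endomorphism of $L$ is of this form for a unique $s$.

Let $\pi:Y\to T$ be flat and projective. Suppose that on every fibre the cohomology of $L$ is one-dimensional and lies in degree $d$. Then $\Lambda=R^d\pi_*L$ is a line bundle whose formation commutes with base change, and the other direct images vanish. The map $\varphi_s$ induces a $q$-linear endomorphism of $\Lambda$, which we write $\varphi_{\tau(s)}$. This defines an $\cO_T$-linear map
$$\tau:\pi_*L^{1-q}\longrightarrow\Lambda^{1-q}.$$
By construction $\tau$ commutes with base change, with twisting by line bundles from $T$, and with composition of morphisms of this kind.

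For $Q=q^m$ put $N(s)=s^{(Q-1)/(q-1)}$, a section of $L^{1-Q}$. Then $\varphi_s^m=\varphi_{N(s)}$. The traces relative to $Q$ and to $q$ therefore satisfy
\begin{equation}\label{norm}
\tau(N(s))=N(\tau(s)).
\end{equation}

\pt{Rational points.}\label{fulton}
Suppose that $Y$ is proper over $\F_q$, not necessarily smooth. Fulton's fixed point formula \cite{Fu} reads
$$\sum_{x\in Y(\F_q)}s(x)=\sum_i(-1)^i\operatorname{Tr}\bigl(\varphi_s\mid H^i(Y,L)\bigr).$$
So the sum is zero if $L$ has no cohomology. It is $(-1)^d\tau(s)$ if the cohomology is a line in degree $d$. Both statements are linear in $s$, so they extend to sections defined over $k$.

\pt{Kummer sheaves.}\label{kummer}
The equation $v-sv^q=b$ defines a surjective \'etale morphism. Hence there is an exact sequence of \'etale sheaves
$$0\longrightarrow\cF_s\longrightarrow L\xrightarrow{\,1-\varphi_s\,}L\longrightarrow0,$$
which defines $\cF_s$. Its stalk has dimension one over $\F_q$ where $s\neq0$, and is zero elsewhere. Looking at stalks, we see that $\cF_s$ commutes with pullback and that $\cF_s\otimes\cF_{s'}\simeq\cF_{s\otimes s'}$. In the situation of (\ref{trace}), applying $R\pi_*$ to the sequence gives
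\begin{equation}\label{push}
R\pi_*\cF_s\,[d]\simeq\cF_{\tau(s)}.
\end{equation}

\section{The stack $\M$ and its theta functions.}

From now on the notation is that of (\ref{th:A}).

\pt{Line bundles.}\label{pic}
The stack $\M$ is smooth and connected, of dimension $(g-1)\dim G+n\dim G/B$. It is the stack of torsors under the Bruhat--Tits group scheme on $X$ which is of Iwahori type along $S$. We write $E_0$ for the trivial torsor. For $E\in\M$, let $\fa(E)\subset\operatorname{ad}E$ be the sheaf of infinitesimal automorphisms preserving the flags. The fibre of $\omega_\M$ at $E$ is $\det R\Gamma(X,\fa(E))$.

We use the following extensions of \cite{LS} to characteristic $p$ (\cite{F2,He,BH}). The passage from $\Bun_G$ to $\M$ in $(b)$ holds because $\M\to\Bun_G$ is a $(G/B)^n$-bundle.

\smallskip
$(a)$ Modifying $E_0$ at $p_1$ defines a morphism $\Fl\to\M$ from the affine flag variety. It has sections locally for the \'etale topology.

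$(b)$ The group $\Pic(\M)$ is free abelian, a class being given by a level and $n$ weights. For every smooth connected variety $U$ we have $H^0(\M\times U,\cO)=H^0(U,\cO)$ and $\Pic(\M\times U)=\Pic(\M)\oplus\Pic(U)$.
\smallskip

The bundle $\omega_\M^{-1}$ has level $2h$ and weights $2\rho$, so $\omega_\M$ has a square root $\K$, unique up to isomorphism. It has degree $-1$ on the fibres of the simple fibrations. It descends to any finite field over which $X$ and the $p_i$ are defined, since such a field has trivial Brauer group.

\begin{stmt}{Lemma}\label{cell}
The spaces $H^0(\M,\omega_\M^{-m})$ have finite dimension. There are a Schubert cell $\A^M\subset\Fl$ and a constant $C$ such that pullback embeds the ring $\bigoplus_{m\geq0}H^0(\M,\omega_\M^{-m})$ into $\bigoplus_{m\geq 0}k[\A^M]_{\leq Cm}$, the index denoting the degree.
\end{stmt}

\begin{proof}
By (\ref{pic})$(a)$ some integral affine scheme, smooth over $\M$, lifts to $\Fl$. The lift lies in a Schubert variety $X_w$. Since $\M$ is integral, sections of line bundles on $\M$ inject into sections on the projective variety $X_w$.

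Trivialize $\omega_\M^{-1}$ on the open cell $\A^M$ of $X_w$. The degree of a polynomial is its pole order along the hyperplane at infinity. This valuation has a centre on $X_w$, so the pole order of a section of $\omega_\M^{-m}$ is at most a constant times $m$.
\end{proof}

\begin{stmt}{Proposition}\label{verlinde}
For $m\geq1$ let $v_m$ be the Verlinde number of genus $g$ and level $2mh$, with $n$ weights equal to $2m\rho$. Then $h^0(\M,\omega_\M^{-m})\geq v_m$. We have $v_m>0$ if $g\geq1$ or $n$ is even. If $n$ is even, then $v_m\geq c'm^{\dim\M}$ for some $c'>0$.
\end{stmt}

\begin{proof}
Lift $(X,S)$ to the ring $W$ of Witt vectors of $k$. We get a smooth stack $\M_W$ with connected fibres. On its generic fibre the space of sections of $\omega^{-m}$ has dimension $v_m$ (\cite{LS,T,F1}). Each such section extends to $\M_W$ after multiplication by a power of $p$, and no nonzero section is divisible by all powers of $p$. As $W$ is complete, $H^0(\M_W,\omega^{-m})$ is therefore free of rank $v_m$. Its reduction modulo $p$ injects into $H^0(\M,\omega_\M^{-m})$.

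Put $\Lambda=2m\rho$. It is self-dual, so in the fusion ring $\Lambda\cdot\Lambda$ contains the unit. Also $(m\rho)\cdot(m\rho)$ contains its Cartan component $\Lambda$. The factorization rules give $v_m>0$ for $n$ even. For $n$ odd and $g\geq1$ they give the same conclusion, by labelling one handle with $m\rho$.

Finally, in terms of the modular matrix,
$$v_m=\sum_\mu S_{0\mu}^{2-2g}\,(S_{\Lambda\mu}/S_{0\mu})^n.$$
The ratios are real because $\Lambda$ is self-dual, so for $n$ even all terms are nonnegative. With $\kappa=(2m+1)h$, the number $S_{00}$ has order $\kappa^{-\dim G/2}$, and
$$\frac{S_{\Lambda0}}{S_{00}}=\prod_{\alpha>0}\frac{\sin(\pi(\alpha,\rho)/h)}{\sin(\pi(\alpha,\rho)/\kappa)}$$
has order $\kappa^{\dim G/B}$. The term $\mu=0$ thus has order $m^{\dim\M}$.
\end{proof}

The next lemma is the Hilbert--Mumford argument, in the form used in \cite{He2}.

\begin{stmt}{Lemma}\label{support}
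Suppose that $X$ and the $p_i$ are defined over $\F_q$. A section of $\omega_\M^{-m}$, $m>0$, vanishes at all but finitely many isomorphism classes in $\M(\F_q)$.
\end{stmt}

\begin{proof}
Suppose that the section does not vanish at $E$. Take a reduction of the underlying $G$-bundle to a maximal parabolic subgroup, and let $\mathfrak n\subset\operatorname{ad}E$ be the bundle of nilradicals. Conjugation by the central cocharacter of a Levi subgroup, acting with positive weights on the nilradical, degenerates the bundle to one induced from the Levi subgroup. The flags have limits. We obtain a $\mathbb G_m$-equivariant map $\A^1\to\M$ sending $1$ to $E$.

At the origin $\fa$ splits into weight spaces $\fa_l$, and $\mathbb G_m$ acts on $\omega_\M^{-1}$ with weight
$$-\sum_ll\,\chi(\fa_l)=-c\deg\mathfrak n+O(1).$$
Here $c>0$ and the error term are independent of $E$. The section pulls back to a nonzero equivariant section over $\A^1$, so this weight is nonnegative. Hence $\deg\mathfrak n$ is bounded above for all such reductions. By reduction theory \cite{Ha} only finitely many bundles over $\F_q$ satisfy such a bound.
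\end{proof}

\section{Schubert varieties.}

\pt{}\label{schubert}
Let $\Gr$ be the affine grassmannian of $G$. Its Schubert variety $\Gr^{\leq\lambda}$ has dimension $d_\lambda$ and contains the base point, and the complement of its open orbit $\Gr^\lambda$ has codimension at least $2$. We recall the following from \cite{F2,PR}.

\smallskip
$(a)$ Schubert varieties in $\Gr$ and $\Fl$ are normal and Cohen--Macaulay. They are Frobenius split compatibly with their Schubert subvarieties. In particular their finite unions are Frobenius split, and intersections of such unions are reduced.

$(b)$ A line bundle on $\Fl$ is determined by its degrees on the one-dimensional Schubert varieties. It is ample if these degrees are positive.
\smallskip

Let $\K_0$ be the line bundle on $\Fl$ with all degrees equal to $-1$, and let $o$ be the base point. All of this is defined over $\F_p$.

We also use a standard vanishing statement. Let $Z$ be projective, Frobenius split and Cohen--Macaulay of pure dimension $d$, and let $L^{-1}$ be ample. Then
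\begin{equation}\label{vanish}
H^i(Z,L)=0\quad\text{for }i<d.
\end{equation}
Indeed this group embeds in $H^i(Z,L^{p^\nu})$, which vanishes for large $\nu$ by Serre duality.

\begin{stmt}{Lemma}\label{spherical}
Let $y\in X-S$, and map $\Gr^{\leq\lambda}$ to $\M$ by modifying $E_0$ at $y$. The pullback of $\K$ is the dualizing sheaf of $\Gr^{\leq\lambda}$. Its cohomology is a line in degree $d_\lambda$. Moreover $H^1(\Gr^{\leq\lambda},\cO)=0$.
\end{stmt}

\begin{proof}
The pullback of $\K^2$ is $\det R\Gamma(\operatorname{ad}E')\otimes\det R\Gamma(\operatorname{ad}E_0)^{-1}$, which is $G$-linearized. At the point $t^\lambda$, the summand of $\operatorname{ad}E'$ of root $\alpha$ is $\cO(m_\alpha y)$ with $m_\alpha=-\langle\alpha,\lambda\rangle$. The maximal torus therefore acts on the fibre with weight $\sum_\alpha m_\alpha\alpha$.

The tangent space of $\Gr^\lambda$ at $t^\lambda$ is $\operatorname{ad}E_0/(\operatorname{ad}E_0\cap\operatorname{ad}E')$. So the canonical bundle has weight
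$$\sum_{m_\alpha<0}m_\alpha\alpha=\tfrac12\sum_\alpha m_\alpha\alpha.$$
Now $\Gr^\lambda$ is an affine bundle over the flag variety $G\cdot t^\lambda$. Its Picard group is thus torsion free, and a linearized bundle of weight zero is trivial. This proves the first assertion on $\Gr^\lambda$, and it extends to $\Gr^{\leq\lambda}$ by normality. The others follow from (\ref{vanish}) and Serre duality.
\end{proof}

\begin{stmt}{Lemma}\label{count}
Let $Z\subset\Fl$ be a nonempty finite union of Schubert varieties, with its reduced structure. For every $s\in H^0(Z,\K_0^{1-q})$ we have
$$\sum_{x\in Z(\F_q)}s(x)=\chi(Z,\K_0)\,s(o).$$
\end{stmt}

\begin{proof}
We argue by induction on the number of cells. The case $Z=\{o\}$ is clear.

If $Z$ is reducible, write $Z=Z'\cup Z''$ with smaller unions. The scheme $Z'\cap Z''$ is reduced, so it is again such a union. Both sides of the formula satisfy inclusion and exclusion, and we conclude by induction.

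If $Z=X_w$ with $w\neq1$, choose a simple reflection $r$ with $wr<w$. Then $X_w$ is a $\PP^1$-bundle over its image in the partial flag variety attached to $r$, and $\K_0$ has degree $-1$ on the fibres. So $\K_0$ has no cohomology on $Z$, and both sides vanish by (\ref{fulton}).
\end{proof}

\section{The Hecke correspondence.}

\pt{}\label{hecke}
Consider the stack of quadruples $(E,E',y,\beta)$, where $E,E'\in\M$, $y\in X$, and $\beta$ is an isomorphism from $E'$ to $E$ over $X-y$. The point $y$ may belong to $S$. Put
$$\pi(E,E',y,\beta)=(E,y),\qquad\pi'(E,E',y,\beta)=E'.$$
The fibre of $\pi$ is isomorphic to $\Gr$ if $y\notin S$ and to $\Fl$ if $y\in S$. Let $\Hk_\lambda$ be the reduced closure of the locus where $y\notin S$ and $\beta$ has type $\leq\lambda$. It contains the \emph{unit section} $E'=E$.

Locally for the smooth topology on $\M\times X$, the stack $\Hk_\lambda$ is a pullback of the global Schubert variety
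$$\cY_\lambda=\pi^{-1}(\{E_0\}\times X)\cap\Hk_\lambda,$$
which is flat and projective over $X$. We need two theorems on its fibre at $p_i$. By Zhu \cite{Z}, this fibre is the \emph{reduced} union
$$Z_\lambda=\bigcup_{\mu}X_{t^\mu}\subset\Fl,$$
where $\mu$ runs over the Weyl orbit of $\lambda$. By Haines and Richarz \cite{HR} (see also \cite{C2}), it is Cohen--Macaulay, $p$ being odd.

Put $\cP=\pi'^*\K\otimes\pi^*\K^{-1}$. This bundle is trivialized along the unit section, and its inverse is ample on the fibres of $\pi$. On a fibre over $S$ it is isomorphic to $\K_0$, by (\ref{pic}) and (\ref{schubert})$(b)$.

\begin{stmt}{Proposition}\label{main}
There is a line bundle $A_\lambda$ on $X$ such that
$$R\pi_*\pi'^*\K\,[d_\lambda]\simeq\K\boxtimes A_\lambda^{-1},$$
compatibly with base change. Over $\M\times\{p_i\}$ the trace $\tau$ is restriction to the unit section, multiplied by a nonzero element of the line $A_\lambda^{q-1}(p_i)$.
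\end{stmt}

\begin{proof}
Write $d=d_\lambda$.

\smallskip\noindent\emph{Step 1.}
Every fibre of $\pi$ is Frobenius split and Cohen--Macaulay of pure dimension $d$. By (\ref{vanish}), $\cP$ has cohomology only in degree $d$ on each of them. Its Euler characteristic is constant, as $\pi$ is flat and $\M\times X$ is connected. It equals $1$ by Lemma \ref{spherical}. Hence we are in the situation of (\ref{trace}), and $\cN=R^d\pi_*\cP$ is a line bundle on $\M\times X$.

\smallskip\noindent\emph{Step 2.}
In particular $\chi(Z_\lambda,\K_0)=1$. Since $d$ is even, (\ref{fulton}) and Lemma \ref{count} give
$$\tau(s)=\sum_{x\in Z_\lambda(\F_q)}s(x)=s(o)\qquad\text{for all }s\in H^0(Z_\lambda,\K_0^{1-q}).$$
By Frobenius splitting, $\K_0^{1-q}$ has no higher cohomology on $Z_\lambda$ and has a section which does not vanish at $o$.

So over $\M\times\{p_i\}$ the sheaf $\pi_*\cP^{1-q}$ is a vector bundle with two surjections onto line bundles: the trace onto $\cN^{1-q}$, and restriction to the unit section onto $\cO$. Their kernels agree at every $k$-point, hence agree, because $\M$ is reduced. Thus $\tau$ is restriction to the unit section multiplied by a nowhere vanishing section $u_i$ of $\cN^{1-q}$ over $\M\times\{p_i\}$.

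\smallskip\noindent\emph{Step 3.}
The existence of $u_1$ shows that the component of $\cN$ in $\Pic(\M)$ is torsion. By (\ref{pic})$(b)$ it is zero, and $\cN$ is the pullback of a line bundle $A_\lambda^{-1}$ on $X$. The $u_i$ are then constant.
\end{proof}

We normalize $A_\lambda^{-1}$ to be the restriction of $\cN$ to $\{E_0\}\times X$. Then the isomorphism of the proposition is canonical. It is defined over every finite field of definition of $X$ and the $p_i$.

\begin{stmt}{Proposition}\label{degree}
We have $A_\lambda^2\simeq\Omega_X(S)^{d_\lambda}$.
\end{stmt}

\begin{proof}
Relative duality for the flat Cohen--Macaulay morphism $\cY_\lambda\to X$ gives a map
$$\gamma:\cP\otimes\pi^*A_\lambda\longrightarrow\omega_{\cY_\lambda/X}$$
which is nonzero on every fibre. It is an isomorphism over $X-S$ by Lemma \ref{spherical}.

Over $p_i$ it is a generator of the line $H^0(Z_\lambda,\omega_{Z_\lambda}\otimes\K_0^{-1})$. As $Z_\lambda$ is reduced and Cohen--Macaulay, this generator is nonzero at the generic point of some component $X_{t^\mu}$. Its zero locus is stable under the Iwahori group, so it does not vanish at $t^\mu$. The coweight $\mu$ depends only on $Z_\lambda$ and can be taken the same for all $i$.

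Let $\sigma:X\to\cY_\lambda$ be the section obtained by modifying the trivial bundle under the maximal torus by $\mu$ at $y$. On each fibre it lies in an open orbit, hence in the smooth locus. We conclude that
$$A_\lambda\simeq\sigma^*(\omega_{\cY_\lambda/X}\otimes\cP^{-1}).$$

It remains to compute. The summand $N_\alpha$ of $\fa(E_0)$ of root $\alpha$ is $\cO$ for $\alpha>0$ and $\cO(-S)$ for $\alpha<0$. That of $\fa(\sigma(y))$ is $N_\alpha(m_\alpha y)$, with $m_\alpha=-\langle\alpha,\mu\rangle$. For a line bundle $N$ and an integer $m$, the lines $\det R\Gamma(N(my))\otimes\det R\Gamma(N)^{-1}$ form, as $y$ varies, the line bundle
$$D(N,m)=N^m\otimes\Omega_X^{-m(m+1)/2}.$$
The tangent space of the orbit of $\sigma(y)$ is $\bigoplus_{m_\alpha<0}N_\alpha/N_\alpha(m_\alpha y)$, also when $y\in S$. Therefore
$$\sigma^*\omega_{\cY_\lambda/X}=\bigotimes_{m_\alpha<0}D(N_\alpha,m_\alpha),\qquad\sigma^*\cP^2=\bigotimes_\alpha D(N_\alpha,m_\alpha).$$
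For $m_\alpha=-m<0$ we have
$$D(N_\alpha,-m)\otimes D(N_{-\alpha},m)^{-1}=(N_\alpha\otimes N_{-\alpha})^{-m}\otimes\Omega_X^m=\Omega_X(S)^m.$$
The bundle $A_\lambda^2$ is the product of these factors, and the integers $m$ add up to $d_\lambda$.
\end{proof}

\section{The Hecke operators.}

\pt{Definition.}\label{def}
By Proposition \ref{main} we may apply (\ref{trace}) to $\pi$ and $L=\pi'^*\K$. For $s\in V_q$ we put
$$H_\lambda s=\tau(\pi'^*s)\in H^0\bigl(\M\times X,\K^{1-q}\boxtimes A_\lambda^{q-1}\bigr)=V_q\otimes H^0(X,A_\lambda^{q-1}).$$
This is $k$-linear in $s$.

\pt{Several points.}\label{several}
Fix $E\in\M(k)$, distinct points $y_1,\dots,y_e$ of $X-S$, and dominant coweights $\lambda_1,\dots,\lambda_e$. Let $Y_j$ be the fibre of $\Hk_{\lambda_j}$ over $(E,y_j)$, and $\cP_j$ the restriction of $\cP$ to it. Simultaneous modification defines a morphism $\pi'_Y$ from $Y=\prod_jY_j$ to $\M$. Put $\cP_Y=\pi_Y'^*\K\otimes\K_E^{-1}$.

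The restriction of $\cP_Y$ to the $j$-th axis is $\cP_j$. Since $H^1(Y_j,\cO)=0$, we have $\Pic(Y)=\prod_j\Pic(Y_j)$. So there is a unique isomorphism $\cP_Y\simeq\cP_1\boxtimes\dots\boxtimes\cP_e$ which is the identity at the base point. By the K\"unneth formula, $\pi_Y'^*\K$ has cohomology only in top degree, and
\begin{equation}\label{kunneth}
H^{\dim Y}(Y,\pi_Y'^*\K)\simeq\K_E\otimes\bigotimes_jA_{\lambda_j}(y_j)^{-1}.
\end{equation}
The $Y_j$ have even dimension, so (\ref{kunneth}) does not depend on the numbering of the points.

\begin{stmt}{Lemma}\label{fubini}
Under the isomorphism $(\ref{kunneth})$,
$$\tau(\pi_Y'^*s)=\bigl(H_{\lambda_1}(y_1)\cdots H_{\lambda_e}(y_e)\,s\bigr)(E).$$
\end{stmt}

\begin{proof}
For $e=1$ this is the definition. Let $r:Y\to Y'=\prod_{j<e}Y_j$ be the projection. It is the pullback of $\Hk_{\lambda_e}\to\M\times X$ by $(\pi'_{Y'},y_e)$. So Proposition \ref{main} gives an isomorphism
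$$R^{d_{\lambda_e}}r_*\pi_Y'^*\K\simeq\pi_{Y'}'^*\K\otimes A_{\lambda_e}(y_e)^{-1},$$
under which the trace along $r$ sends $\pi_Y'^*s$ to $\pi_{Y'}'^*(H_{\lambda_e}(y_e)s)$.

The decomposition $\cP_Y\simeq\cP_{Y'}\boxtimes\cP_e$ gives a second isomorphism between the same line bundles. The two agree at the base point, hence everywhere, as $Y'$ is projective and integral. We conclude by induction.
\end{proof}

\pt{Proof of Theorem \ref{th:A}.}
The square of $A_\lambda$ was computed in Proposition \ref{degree}, and $(c)$ is the last assertion of Proposition \ref{main}.

By Lemma \ref{fubini}, $H_\lambda(y)$ and $H_\mu(y')$ commute when $y,y'$ are distinct points of $X-S$. Their commutator is a section of a vector bundle on $X\times X$, so it vanishes identically. This is $(a)$.

For $(b)$, work over $\M\times(X-S)$. Let $\widetilde\Hk$ classify a modification of type $\leq\lambda$ followed by one of type $\leq\mu$ at the same point. Apply Proposition \ref{main} twice. The pullback of $\K$ from the last bundle has direct image $\K\boxtimes(A_\lambda\otimes A_\mu)^{-1}$, placed in degree $d=d_{\lambda+\mu}$, and the trace of $s$ is $H_\lambda H_\mu s$.

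Composition of modifications is a morphism $\nu:\widetilde\Hk\to\Hk_{\lambda+\mu}$. On each fibre it is proper and birational with normal target. There $\nu_*\cO=\cO$, and for $i>0$ the support of $R^i\nu_*\cO$ has dimension at most $d-i-1$. By the Leray spectral sequence, pullback by $\nu$ is surjective on $H^d$. It is therefore an isomorphism between the two line bundles on $\M\times(X-S)$, and it commutes with $\varphi_s$. By (\ref{pic})$(b)$ it comes from $X-S$. This proves $(b)$.\hfill$\square$

\section{Eigensheaves and automorphic forms.}

\pt{Proof of Theorem \ref{th:B}.}
We have $V_q=H^0(\M,\omega_\M^{-m})$ with $m=(q-1)/2$. The assertions on its dimension are Lemma \ref{cell} and Proposition \ref{verlinde}. Expand each $H_\lambda$ in a basis of $H^0(X,A_\lambda^{q-1})$. The coefficients commute by Theorem \ref{th:A}$(a)$, so they have a common eigenvector when $V_q\neq0$. This proves $(a)$.

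For any $s\in V_q$, formula (\ref{push}) and the definition (\ref{def}) give
$$R\pi_*\pi'^*\cF_s\,[d_\lambda]\simeq\cF_{H_\lambda s}.$$
If $H_\lambda s=s\otimes a_\lambda$, the right side is $\cF_s\boxtimes\cF_{a_\lambda}$ by (\ref{kummer}). Both factors have generic rank one, since $s\neq0$ and $a_\lambda(p_1)\neq0$.

Finally, $\K$ has degree $-1$ on the fibres of a simple fibration, so its derived direct image is zero. By the exact sequence of (\ref{kummer}) the same holds for $\cF_s$.\hfill$\square$

\pt{Proof of Theorem \ref{th:C}.}

\smallskip\noindent\emph{Step 1.}
The support of $f_s$ is finite by Lemma \ref{support}. Its sum over a rational fibre of a simple fibration is zero by (\ref{fulton}), as $\cO_{\PP^1}(-1)$ has no cohomology.

Let $E\in\M(\F_q)$, and form the variety $Y$ of (\ref{several}) for the points $y_1,\dots,y_e$ above $y$, with all $\lambda_j=\lambda$. It is defined over $\F_q$, and $Y(\F_q)$ is the set of modifications of $E$ at $y$ of type $\leq\lambda$. The isomorphism (\ref{kunneth}) is canonical and independent of the numbering, so it is defined over $\F_q$. By (\ref{fulton}) and Lemma \ref{fubini},
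$$(T_{y,\lambda}f_s)(E)=\sum_{E'\in Y(\F_q)}s(E')=\tau(\pi_Y'^*s)=\bigl(H_\lambda(y_1)\cdots H_\lambda(y_e)s\bigr)(E).$$
This proves $(a)$.

\smallskip\noindent\emph{Step 2.}
Let $s$ be an eigenvector defined over $\F_Q$. Then the $a_\lambda$ are defined over $\F_Q$ too. By (\ref{norm}), $N(s)$ is an eigenvector in $V_Q$ with eigenvalues $N(a_\lambda)$. The function it defines on $\M(\F_Q)$ is $E\mapsto\Nm s(E)$.

Apply $(a)$ with $Q$ in place of $q$, at a closed point $y$ of degree $e$ over $\F_Q$. Write $a_\lambda(y)=\alpha\,\varepsilon^{q-1}$, where $\varepsilon$ is a basis of $A_\lambda(y)$ over the residue field. The eigenvalue of $T_{y,\lambda}$ is
$$\prod_{j=0}^{e-1}\alpha^{Q^j(Q-1)/(q-1)}=\alpha^{(Q^e-1)/(q-1)}=\Nm a_\lambda(y).$$
On the cell $\A^M$ of Lemma \ref{cell}, $s$ is a nonzero polynomial. It does not vanish on all of $\A^M(\F_Q)$ once $Q$ exceeds its degree. This proves $(b)$.

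\smallskip\noindent\emph{Step 3.}
Suppose that $n$ is even. By Proposition \ref{verlinde} there is a nonzero $t\in H^0(\M,\omega_\M^{-1})$. Take $C\geq2$ in Lemma \ref{cell}, and for large $Q$ put $m=\lfloor(Q-1)/C\rfloor-1$. For $u\in H^0(\M,\omega_\M^{-m})$ consider
$$s=t^{(Q-1)/2-m}\,u\in V_Q.$$
If $f_s=0$ on $\M(\F_Q)$, then the polynomial $tu$ vanishes on $\A^M(\F_Q)$. Its degree is at most $C(m+1)<Q$, so it is zero, and $u=0$.

The space of the $f_s$ thus has dimension at least $v_m\geq c'm^{\dim\M}$. It is stable under the Hecke operators by $(a)$. This proves $(c)$.\hfill$\square$

\end{document}
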